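\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0mm}%
{\medskipamount}{-1em}{\normalfont\normalsize}}
\makeatother

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hMU}{\widehat{MU}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Formal group laws and the divisibility of\\ Miller--Morita--Mumford classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Miller--Morita--Mumford class $\kappa_{n-1}$ of an oriented
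surface bundle is divisible in integral cohomology by
$D_n=\prod_{(p-1)\mid n}p^{1+\nu_p(n)}$. For even $n$ this is the denominator of
$B_n/n$. Galatius, Madsen and Tillmann proved this modulo torsion and showed that
no larger number is possible. The integral statement is a conjecture of Galatius.

We prove the same divisibility in the Chow groups of the base of a smooth
projective family of curves over an arbitrary field. In characteristic zero this
is a conjecture of Pappas.

Both results are obtained by regarding the family as a cobordism cycle of negative
degree. This reduces them to a single statement about the universal $p$-typical
formal group law.
\end{abstract}

\section{Introduction}

The classes $\kappa_i$ of Mumford, Miller and Morita \cite{Mu,Mi,Mo} are the basic
characteristic classes of surface bundles and of families of algebraic curves. By
the theorem of Madsen and Weiss \cite{MW} they freely generate the stable rational
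cohomology of the mapping class groups. Integrally they are far from being
generators. The classical example is Mumford's relation $\kappa_1=12\lambda_1$.

Galatius, Madsen and Tillmann \cite{GMT} determined the largest divisor of the
stable class $\kappa_{n-1}$ in the quotient of integral cohomology by its torsion
subgroup. It is
\[
D_n:=\prod_{p\ \text{prime},\ (p-1)\mid n}p^{1+\nu_p(n)},
\]
where $\nu_p$ is the $p$-adic valuation. They also showed that $\kappa_{n-1}$
vanishes modulo $p$ if $p-1$ divides $n$. Since the cohomology of mapping class
groups contains a great deal of torsion, this leaves open whether $\kappa_{n-1}$
itself is divisible by $D_n$. Galatius \cite{Ga} conjectured that it is, in the
form
\begin{equation}\label{conj}
\kappa_{p^ks(p-1)-1}=0\quad\text{in } H^*(S;\Z/p^{k+1}),\qquad s\ge1,\ k\ge 0,
\end{equation}
for every oriented surface bundle over a space $S$. He proved the case $k=1$ by
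means of secondary characteristic classes.

A different line of attack goes through integral forms of the Riemann--Roch
theorem. Such a formula was proposed by Akita \cite{Ak} and verified for finite
cyclic groups by Akita and Kawazumi \cite{AK}. Madsen \cite{Ma} proved a version in
which the $\kappa$-classes are altered by torsion classes. In algebraic geometry,
Pappas \cite[Section 2]{Pa} obtained for even $n$ and in characteristic zero an
identity $\kappa_{n-1}=D_n\alpha+\gamma$ in the Chow group of the base, with an
explicit bound for the order of the torsion class $\gamma$. He conjectured that one
can take $\gamma=0$. For a prime $p$ dividing $D_n$, his bound is prime to $p$ only
if the digits of $n$ in base $p$ add up to $p-1$. The divisibility of $\kappa_{11}$
by $8$, for example, is not covered by any of these results. To our knowledge both
conjectures have remained open. The analogues of the $\kappa_i$ in generalized
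cohomology theories are studied in the recent preprint \cite{R-W}, whose results
we do not use.

In the present paper we prove \eqref{conj} for all $p$, $s$ and $k$, and we prove
the conjecture of Pappas over every field.

We share the use of cobordism cycles with the construction of smooth cohomology theories by Bunke,
Schick, Schr\"oder and Wiethaup \cite{BSSW}. They do the geometry only once, on
cycles for complex cobordism, where a genus is the fibre integral of a
multiplicative class of the normal bundle. Other theories are then reached by a
change of formal group law. The exactness of this change is controlled by the
regularity of Landweber's sequence $p,v_1,v_2,\dots$ \cite{La}.

A surface bundle is such a cycle, of degree $-2$, and a suitable genus sends it to
a series with terms $\kappa_{n-1}\otimes\beta_n$, where $\beta_n$ is a universal
Bernoulli coefficient. By theorems of Ravenel--Wilson \cite{RW} and Vishik
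\cite{Vi}, the values of the genus on all cycles of degree $-2$ are constrained by
the ring $A$ which classifies homomorphisms from the additive formal group to the
universal $p$-typical one. Unlike the rings in \cite{BSSW}, this ring is not
Landweber exact. In its associated graded ring $p$ is regular, but $v_1$ is a zero
divisor modulo $p$. We compute this failure of regularity exactly. It yields an
injective map which carries the relevant element for $n$ to the one for $pn$, and
each application of this map gains one power of $p$. This induction is the new
ingredient. Its starting point is the instability argument behind the mod $p$
theorem of \cite{GMT}.

In Section \ref{results} we state the main theorem, which concerns arbitrary cycles
of degree $-2$. We deduce the two conjectures from it, as well as a refinement in
smooth cobordism.

In Section \ref{cycles} we recall the facts about cobordism cycles and operations
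that we need, and we reduce the main theorem to a statement about formal groups.

In Section \ref{algebra} we study the ring $A$ and prove this statement.

\section{The divisibility theorem and its consequences}\label{results}

\subsection{Cycles of degree $-2$}

\subsubsection{}\label{setting}
We work in two settings. In the topological one, $S$ is a smooth manifold without
boundary which has the homotopy type of a finite $CW$-complex. A cycle of degree
$-2$ over $S$ is a proper smooth map $\pi\colon W\to S$ with $\dim W=\dim S+2$,
together with a complex structure on its stable normal bundle. We write $T_\pi$ for
the negative of the normal bundle, and $\pi_!$ for the push-forward in cohomology.

In the algebraic setting, $S$ is a smooth quasi-projective variety over a field. A
cycle of degree $-2$ is then a projective morphism $\pi\colon W\to S$ from a smooth
variety with $\dim W=\dim S+1$. We put $T_\pi:=TW-\pi^*TS$ and write $\pi_!$ for
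the push-forward of Chow groups.

\subsubsection{}
We regard a polynomial $c\in\Z[c_1,c_2,\dots]$, where $\deg c_i=i$, as a
characteristic class of virtual complex bundles. The following theorem is our main
result. Its proof is completed in Subsection \ref{final}.

\begin{theorem}\label{main}
For every $n\ge1$ there is a homogeneous polynomial $c\in\Z[c_1,\dots,c_n]$ of
degree $n$ with the following properties.
\begin{enumerate}
\item For a line bundle $L$ we have $c(L)=c_1(L)^n$.
\item For every topological cycle $\pi\colon W\to S$ of degree $-2$, the class
$\pi_!c(T_\pi)$ is divisible by $D_n$ in $H^{2n-2}(S;\Z)$.
\item For every algebraic cycle $\pi\colon W\to S$ of degree $-2$ over a field of
characteristic zero, the class $\pi_!c(T_\pi)$ is divisible by $D_n$ in
$CH^{n-1}(S)$.
\end{enumerate}
\end{theorem}

\subsection{Surface bundles and families of curves}

\subsubsection{}
Let $\pi\colon W\to S$ be a bundle of closed oriented surfaces, or a smooth
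projective morphism with fibres of dimension one. Then $T_\pi$ is represented by a
line bundle, the vertical tangent bundle, and one defines
\[
\kappa_{n-1}:=\pi_!\big(c_1(T_\pi)^n\big).
\]
The other common convention uses the dual line bundle and only changes a sign.

\begin{theorem}\label{top}
For every bundle of closed oriented surfaces over a $CW$-complex $S$ and every
$n\ge1$, the class $\kappa_{n-1}$ is divisible by $D_n$ in $H^{2n-2}(S;\Z)$. In
particular \eqref{conj} holds.
\end{theorem}
\begin{proof}
We must show that $\kappa_{n-1}$ vanishes modulo $D:=D_n$. The ring $\Z/D$ is
injective as a module over itself, so that
$H^*(S;\Z/D)=\Hom(H_*(S;\Z/D),\Z/D)$. We may therefore assume that $S$ is a finite
complex. We replace it by a homotopy equivalent manifold and make the bundle
smooth. An oriented plane bundle is a complex line bundle, so $\pi$ is a cycle of
degree $-2$. Now apply parts 1 and 2 of Theorem \ref{main}.
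\end{proof}

By \cite[Theorem A]{GMT}, for $n\ge2$ and large genus the number $D_n$ cannot be
replaced by a proper multiple.

\subsubsection{}
In the algebraic case the restriction on the characteristic can be removed, since
the universal families lift to $\Z$.

\begin{theorem}\label{chow}
Let $S$ be a smooth quasi-projective variety over an arbitrary field $K$, and let
$\pi\colon W\to S$ be a smooth projective morphism with fibres of dimension one.
Then $\kappa_{n-1}$ is divisible by $D_n$ in $CH^{n-1}(S)$ for every $n\ge1$.
\end{theorem}
\begin{proof}
In characteristic zero this follows from parts 1 and 3 of Theorem \ref{main}.

Let $K$ have characteristic $l>0$. We can assume that $S$ is connected. Choose an
embedding $W\subset\PP^N\times S$ over $S$. After a Veronese embedding, all fibres
$C$ satisfy $H^1(C,\mathcal O(1))=0$. Consider the Hilbert scheme of $\PP^N_\Z$ for
the Hilbert polynomial of these fibres, and let $U$ be the open subscheme of smooth
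curves with $H^1(C,\mathcal O(1))=0$. The normal bundle of such a curve is a
quotient of $\mathcal O(1)^{N+1}$, so its first cohomology vanishes. Hence $U$ is
smooth and quasi-projective over $\Z$.

For the universal curve over $U_\Q$ we already know that $\kappa_{n-1}$ is
divisible by $D_n$. The specialization homomorphism
$CH^*(U_\Q)\to CH^*(U_{\F_l})$ is compatible with proper push-forward and with
Chern classes \cite[Section 20.3]{Fu}. It therefore sends $\kappa_{n-1}$ to
$\kappa_{n-1}$. We conclude by pulling back to $U_K$, and then along the
classifying morphism $S\to U_K$.
\end{proof}

\subsection{Cobordism and smooth extensions}

\subsubsection{}
Let $\pi\colon W\to S$ be a smooth bundle of closed oriented surfaces over a closed
manifold. Using the Euler class $e$ of complex cobordism we define
$\kappa^{MU}_{n-1}:=\pi_!(e(T_\pi)^n)\in MU^{2n-2}(S)$.

Let $\hMU$ be the smooth extension constructed in \cite{BSSW}. We only use that
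$\hMU(S)\to MU(S)$ is a surjection of $MU^*$-modules whose kernel is a quotient of
a real vector space.

\begin{theorem}\label{smooth}
Every lift $\hat\kappa\in\hMU^{2n-2}(S)$ of $\kappa^{MU}_{n-1}$ can be written as a
finite sum
\[
\hat\kappa=D_n\,\hat y_0+\sum_{i\ge 1} a_i\,\hat y_i,\qquad
\hat y_0\in\hMU^{2n-2}(S),\quad a_i\in MU^{-2i},\quad \hat y_i\in\hMU^{2n-2+2i}(S),
\]
where each $i$ may occur several times. The same relation then holds in
$\hat R(S)=\hMU(S)\otimes_{MU^*}R$ for every Landweber exact ring $R$.
\end{theorem}
\begin{proof}
We can assume that $S$ is connected. Let $c$ be as in Theorem \ref{main}, and let
$s_c$ be the associated Landweber--Novikov operation (see \ref{ops}). Then
$\kappa_{n-1}^{MU}=s_c[\pi]$.

The class $[\pi]\in MU^{-2}(S)$ is given by a map from $S$ to a component of the
space $Y$ of Theorem \ref{wilson}. This component is simply connected because
$\pi_3MU=0$, and its homology is free, even and of finite type. So $[\pi]$ is
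pulled back from a class $\iota\in MU^{-2}(Y')$, where $Y'$ is a finite complex
with cells in even dimensions only. For such a complex we have
$MU^*(Y')\otimes_{MU^*}\Z=H^*(Y';\Z)$. By part 2 of Theorem \ref{main}, applied to
a manifold homotopy equivalent to $Y'$, the image of $s_c\iota$ in this ring is
divisible by $D_n$.

Pulling back to $S$ gives a relation of the required form for $\kappa_{n-1}^{MU}$.
We lift its terms to $\hMU(S)$. The resulting error lies in a divisible group and
can be absorbed into $\hat y_0$.
\end{proof}

\section{Cobordism cycles and the $p$-typical genus}\label{cycles}

\subsection{Characteristic classes as operations}

\subsubsection{}\label{ops}
The group $MU^{-2}(S)$ is the group of bordism classes of topological cycles of
degree $-2$; see \cite{Qu} or \cite[Section 3]{BSSW}. Let $c$ be a homogeneous
polynomial of degree $n$. Evaluating it on the Conner--Floyd Chern classes gives
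the Landweber--Novikov operation $s_c[\pi]:=\pi_!c(T_\pi)\in MU^{2n-2}(S)$. Its
composition with the Thom map is a stable cohomology operation
\[
\theta_c\colon MU^{-2}(S)\to H^{2n-2}(S;\Z),\qquad \theta_c[\pi]=\pi_!c(T_\pi).
\]

In characteristic zero, an algebraic cycle of degree $-2$ defines a class in the
algebraic cobordism group $\Omega^{-1}(S)$ of Levine and Morel \cite{LM}. The same
formula defines an additive operation $\theta_c\colon\Omega^{-1}\to CH^{n-1}$ which
commutes with pull-backs.

\subsubsection{}
Both kinds of operations are detected on products of projective spaces.

\begin{theorem}[Wilson \cite{Wi}, Ravenel--Wilson \cite{RW}]\label{wilson}
Let $Y$ be the space which represents $MU^{-2}$. The integral homology of each
component of $Y$ is free, of finite type, and concentrated in even degrees. The
group $H_*(Y;\Z)$ is spanned by the images of the homology of the spaces
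$(\CP^N)^s$ under all maps $(\CP^N)^s\to Y$, for $N,s\ge0$.
\end{theorem}

In \cite{RW} the last assertion appears in the following form. The homology of the
even spaces of the spectrum $MU$ is generated, under the two products of the Hopf
ring, by the classes of points and the image of $H_*(\CP^\infty)$. Every product of
such generators comes from a product of projective spaces.

\begin{theorem}[Vishik {\cite[Theorem 5.1]{Vi}}]\label{vishik}
Consider smooth quasi-projective varieties over a field of characteristic zero. An
additive operation $\Omega^a\to CH^b/m$ which vanishes on all varieties $(\PP^N)^s$
is zero.
\end{theorem}

\begin{lem}\label{detect}
Let $m\ge 1$. If the values of $\theta_c$ on all products of projective spaces are
divisible by $m$, then so are all its values. This holds in the topological
setting, and in the algebraic setting in characteristic zero.
\end{lem}
\begin{proof}
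In the topological setting, $\theta_c$ modulo $m$ is represented by a class in
$H^{2n-2}(Y;\Z/m)=\Hom(H_{2n-2}(Y;\Z),\Z/m)$. This class vanishes by Theorem
\ref{wilson}. In the algebraic setting we use Theorem \ref{vishik}.
\end{proof}

\subsection{Power series and the $p$-typical genus}

\subsubsection{}\label{typical}
From now on we fix a prime $p$. We write $[x^i]f$ for the coefficient of $x^i$ in a
power series $f$. Let $\cH:=\Z_{(p)}[\ell_1,\ell_2,\dots]$, graded by
$\deg\ell_j=p^j-1$, and put $\ell_0:=1$. We define
\[
\log(y):=\sum_{j\ge0}\ell_jy^{p^j},\qquad
\exp(x)=\sum_{i\ge1}b_ix^i:=\log^{-1}(x),\qquad
F(y,z):=\exp(\log y+\log z).
\]
The coefficient $b_i\in\cH$ has degree $i-1$.

The Araki generators $v_0=p,v_1,v_2,\dots$ are defined by
$p\ell_j=\sum_{i=0}^j\ell_iv_{j-i}^{p^i}$. The formal group law $F$ has
coefficients in $V:=\Z_{(p)}[v_1,v_2,\dots]$, and its $p$-series $[p](y)$ is the
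$F$-sum of the terms $v_jy^{p^j}$, $j\ge0$; see \cite[Appendix A2.2]{Ra}. Let
$I:=(p,v_1,v_2,\dots)\subset V$. The recursion shows that
\begin{equation}\label{vj}
v_j\in p\ell_j+p^2\cH\qquad(j\ge0).
\end{equation}
In particular $V\subset\cH$ and $I\subset p\cH$. For degree reasons
$F(y,z)\equiv y+z$ modulo $I$. Hence
\begin{equation}\label{pseries}
[p](y)\equiv\sum_{j\ge0}v_jy^{p^j}\pmod{I^2}.
\end{equation}

\subsubsection{}
Let $\Phi=\sum_n\Phi_n$ be the multiplicative characteristic class with
coefficients in $\cH$ whose value on a line bundle with first Chern class $x$ is
$x/\exp(x)$. Its component $\Phi_n$ is a polynomial of degree $n$ in the Chern
classes with coefficients in $\cH_n$.

\begin{ddd}
We put $\beta_n:=[x^n]\,(x/\exp(x))\in\cH_n$. We let $\Lambda_n\subset\cH$ be the
$V$-submodule generated by the products $b_{i_1}\cdots b_{i_s}$ with $s\ge0$ and
$i_1+\dots+i_s=n-1$.
\end{ddd}

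Up to the factor $n!$, the $\beta_n$ are the $p$-typical versions of the universal
Bernoulli numbers studied by H.~Miller \cite{HM} and Clarke \cite{Cl}.

\subsubsection{}
The formula $r[\pi]:=\pi_!\Phi(T_\pi)$ makes sense for cycles of any degree. It
defines a natural transformation of rings from $MU^*(S)$ to $H^*(S;\cH)$, and
likewise from $\Omega^*(S)$ to $CH^*(S)\otimes\cH$; see \cite{Qu,LM} and compare
\cite[Section 3.4]{BSSW}.

The Euler class $e(L)$ is represented by the zero locus of a section of $L$, whose
normal bundle is $L$. Therefore $r(e(L))=\exp(c_1(L))$. It follows that on
coefficients $r$ is the homomorphism from the Lazard ring which classifies $F$. In
particular it maps the coefficient ring into $V$.

\begin{lem}\label{reduce}
Let $m$ be a power of $p$, and let $\chi\colon\cH\to\Z/m$ be an additive map with
$\chi(\Lambda_n)=0$. Let $c$ be a homogeneous integral polynomial of degree $n$
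whose reduction modulo $m$ is $\chi(\Phi_n)$. Then all values of $\theta_c$ are
divisible by $m$, in both settings of Lemma \ref{detect}.
\end{lem}
\begin{proof}
By Lemma \ref{detect} it suffices to consider a product of projective spaces. A
cobordism class $y$ on such a product is a polynomial in the Euler classes of the
hyperplane bundles $L_i$, with coefficients in the Lazard ring. So $r(y)$ is a
polynomial over $V$ in the series $\exp(x_i)$, where $x_i=c_1(L_i)$. In such an
expression, the coefficient of any monomial of total degree $n-1$ in the $x_i$
belongs to $\Lambda_n$. The class $\theta_c(y)$ modulo $m$ is obtained by applying
$\chi$ to these coefficients, so it vanishes.
\end{proof}

On a line bundle, $\chi(\Phi_n)$ takes the value $\chi(\beta_n)c_1^n$. Our task is
thus to find a map $\chi$ with $\chi(\Lambda_n)=0$ and $\chi(\beta_n)=1$ for
$m=p^{1+\nu_p(n)}$.

As an example, take $p=3$ and $n=6$. Then $\cH_6=\Z_{(3)}\ell_1^3$, the part of
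$\Lambda_6$ of degree $6$ is $9\cH_6$, and $\beta_6=7\ell_1^3$. So $\chi$ exists
for $m=9$. In general $\cH_n/(\Lambda_n\cap\cH_n)$ is not cyclic, and it is not
enough to know the order of $\beta_n$ in this group. We have to show that $\beta_n$
keeps its order after reduction modulo $m$.

\section{Homomorphisms from the additive formal group}\label{algebra}

\subsection{The universal homomorphism}

\subsubsection{}
\begin{ddd}
Let $g(x):=\sum_{i\ge1}g_ix^i$ with indeterminates $g_i$. We define $A$ as the
quotient of $V[g_1,g_2,\dots]$ by the coefficients of the series
$g(x+x')-F(g(x),g(x'))$.
\end{ddd}

Thus $g$ is the universal homomorphism from the additive formal group law to $F$.
Rings of this kind occur in \cite{RW} and \cite{Vi}. We will prove all properties
of $A$ that we need.

The homomorphism $\exp(tx)$ gives a map of $V$-algebras
\[
\rho\colon A\to\cH[t],\qquad \rho(g_i)=b_it^i.
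\]
By the definition of $\Lambda_n$ we have
\begin{equation}\label{lambda}
t^{n-1}\Lambda_n\subset\rho(A).
\end{equation}

\subsubsection{}
Let $\partial$ be the invariant derivation of $V[[y]]$, defined by
$(\partial f)(y):=\frac{d}{dz}f(F(y,z))|_{z=0}$. In the coordinate $x=\log y$ it is
$d/dx$. The homomorphism property of $g$ gives the identities
\begin{align}
\frac{d}{dx}f(g(x))&=g_1\cdot(\partial f)(g(x)),\qquad f\in V[[y]],\label{chain}\\
[p](g(x))&=g(px).\label{pg}
\end{align}
Modulo $p$ the series $[p](y)$ starts with $v_1y^p$. So the coefficient of $x^p$ in
\eqref{pg} yields
\begin{equation}\label{zerodiv}
v_1g_1^p\in pA.
\end{equation}

The next lemma is the classical description of the Hasse invariant.

\begin{lem}\label{hasse}
We have $\partial^p=v_1\partial$ on $(V/p)[[y]]$.
\end{lem}
\begin{proof}
Modulo $p$, the operator $\partial^p$ is again an invariant derivation. It is
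therefore the multiple of $\partial$ by the constant $(\partial^py)|_{y=0}$. In
$\cH$ this constant is $p!\,b_p=-(p-1)!\,p\ell_1$. Since
$v_1=(1-p^{p-1})p\ell_1$, it is congruent to $v_1$ modulo $pV$.
\end{proof}

\subsection{The associated graded ring}

\subsubsection{}
Let $P:=\F_p[q_0,q_1,\dots,\xi_0,\xi_1,\dots]$, and put
\[
f_j:=\sum_{i=0}^jq_i\,\xi_{j-i}^{p^i}\quad(j\ge1),\qquad
\Gamma:=P/(f_1,f_2,\dots).
\]
We write $\Gamma^r$ for the part of $\Gamma$ which is homogeneous of degree $r$ in
the $q_i$. Let $\sigma$ be the endomorphism of $P$ with $\sigma(q_i)=q_i$ and
$\sigma(\xi_j)=\xi_{j+1}$.

\begin{lem}\label{regular}
\begin{enumerate}
\item The element $q_0$ is not a zero divisor in $\Gamma$.
\item The formula $z\mapsto q_1\xi_0^{p-1}\sigma(z)$ defines an injective map
$\Gamma/q_0\to\Gamma/q_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $J\ge1$, and consider a common zero of $q_0,f_1,\dots,f_J$ in the affine space
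over $\overline{\F}_p$ with coordinates $q_0,\dots,q_J,\xi_0,\dots,\xi_J$. Let
$a\ge1$ be the least index with $q_a\neq0$, and let $b\ge 0$ be the least index
with $\xi_b\neq0$. If no such index exists we take the value $J+1$. If $a+b\le J$,
then $f_{a+b}=q_a\xi_b^{p^a}\neq0$ at this point, which is impossible. So at least
$J+1$ coordinates vanish, and the common zero locus has codimension $J+1$.

The $J+1$ polynomials are homogeneous for the positive grading with $\deg q_i=1$
and $\deg\xi_j=p^j$. Hence they form a regular sequence in every order. Any
relation in $P$ involves only finitely many variables and finitely many $f_j$. We
conclude that $q_0$ is not a zero divisor in $\Gamma$, and that $f_1$ is not a zero
divisor in
\[
C:=P/(q_0,f_2,f_3,\dots).
\]

In $C$ we have $f_1=q_1\xi_0^p$. Thus $q_1\xi_0^{p-1}$ is not a zero divisor in $C$
either, and multiplication by it is an injective map
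\[
C/\xi_0\to C/(q_1\xi_0^p)=\Gamma/q_0.
\]
Finally, $f_{j+1}\equiv\sigma(f_j)$ modulo $(q_0,\xi_0)$ for all $j\ge1$. So
$\sigma$ induces an isomorphism $\Gamma/q_0\to C/\xi_0$. The map in part 2 is the
composition of these two maps.
\end{proof}

\subsubsection{}
We filter $A$ by the ideals $I^rA$ and $\cH[t]$ by the ideals $p^r\cH[t]$. The
associated graded ring of the second filtration is $(\cH/p)[t,\tau]$, where $\tau$
is the class of $p$ in degree one. By \eqref{vj}, the map $\rho$ respects the
filtrations.

\begin{prop}\label{strict}
\begin{enumerate}
\item There is an isomorphism $\Gamma\cong\gr A$ which sends $q_j$ to the class of
$v_j$ in degree one, and $\xi_j$ to the class of $g_{p^j}$ in degree zero.
\item The map $\varphi:=\gr\,\rho\colon\Gamma\to(\cH/p)[t,\tau]$ is injective.
\item An element $a\in A$ lies in $I^rA$ if and only if $\rho(a)\in p^r\cH[t]$.
\end{enumerate}
\end{prop}
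\begin{proof}
Modulo $I$ the series $g$ is additive, in characteristic $p$. So $g_i\in IA$ unless
$i$ is a power of $p$, and the indicated map $P\to\gr A$ is surjective.

Let $j\ge1$ and compare the coefficients of $x^{p^j}$ in \eqref{pg}. On the right
we get $p^{p^j}g_{p^j}\in I^2A$. On the left, by \eqref{pseries}, we get
$\sum_{i=0}^jv_i\,g_{p^{j-i}}^{p^i}$ modulo $I^2A$. Hence $f_j$ maps to zero, and we
have a surjection $\Gamma\to\gr A$.

Let $\varphi$ be its composition with $\gr\,\rho$. By \eqref{vj},
\begin{equation}\label{phi}
\varphi(q_j)=\tau\ell_j,\qquad \varphi(\xi_j)=b_{p^j}t^{p^j}.
\end{equation}
After inverting $q_0$, the relation $f_j$ eliminates $\xi_j$. Therefore
$\Gamma[q_0^{-1}]=\F_p[q_0^{\pm1},\xi_0,q_1,q_2,\dots]$. These generators are sent
to the algebraically independent elements $\tau,t,\tau\ell_1,\tau\ell_2,\dots$. By
part 1 of Lemma \ref{regular}, $\Gamma$ embeds into $\Gamma[q_0^{-1}]$. So
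$\varphi$ is injective, which proves parts 1 and 2.

For part 3, let $\rho(a)\in p^r\cH[t]$, and suppose that $a\in I^sA$ with $s<r$.
The class of $a$ in $\Gamma^s$ is killed by $\varphi$, so $a\in I^{s+1}A$. We
conclude by induction on $s$. The converse is clear.
\end{proof}

\subsection{The Bernoulli elements}

\subsubsection{}
We now lift a multiple of $\beta_n$ to $A$.

\begin{ddd}
Let $u(y):=[p](y)/y\in V[[y]]$ and $h:=\partial u$. For $n\ge1$ we define
\[
Z_n:=[x^{n-1}]\,h(g(x))\in A.
\]
\end{ddd}

\begin{lem}\label{image}
Let $n=p^kn'$ with $p\nmid n'$. Then $Z_n\in I^{k+1}A$, and its class
$z_n\in\Gamma^{k+1}$ satisfies
\[
\varphi(z_n)=n'\,\tau^{k+1}t^{n-1}\beta_n.
\]
\end{lem}
\begin{proof}
We have $u(\exp x)=\exp(px)/\exp(x)$, which is congruent to $px/\exp(x)$ modulo
$p^2\cH[[x]]$. The series $h(\exp x)$ is its derivative. Therefore
\[
\rho(Z_n)=t^{n-1}\,n\,[x^n]\,u(\exp x)\ \in\ t^{n-1}\big(pn\,\beta_n+p^2n\,\cH\big).
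\]
The claim now follows from Proposition \ref{strict}.
\end{proof}

\subsubsection{}
The following recursion is the central step of the paper.

\begin{prop}\label{recursion}
For all $n\ge1$ we have $z_{pn}=-q_1\xi_0^{p-1}\sigma(z_n)$ in $\Gamma/q_0$.
\end{prop}
\begin{proof}
By Lemma \ref{hasse} we have $\partial^{p-1}h=\partial^pu=v_1h$ modulo $p$. Applying
\eqref{chain} $p-1$ times we obtain
\[
\Big(\frac{d}{dx}\Big)^{p-1}h(g(x))=v_1g_1^{p-1}\,h(g(x))\qquad\text{in }(A/p)[[x]].
\]
We take the coefficient of $x^{p(n-1)}$. On the left it is
$(pn-1)\cdots(pn-p+1)\,Z_{pn}$, which equals $-Z_{pn}$ modulo $p$. Thus
\begin{equation}\label{step1}
Z_{pn}\equiv-v_1g_1^{p-1}\,[x^{p(n-1)}]\,h(g(x))\pmod{pA}.
\end{equation}
By \eqref{zerodiv}, the right-hand side depends on the last factor only through its
class in $\bar A:=A/(p,g_1)$.

Over $\bar A$, equation \eqref{chain} gives $g'(x)=0$. So $g(x)=G(x^p)$ with
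$G(x)=\sum_ig_{pi}x^i$. Since $(x+x')^p=x^p+x'^p$, the series $G$ is again a
homomorphism from the additive formal group law to $F$. It is classified by a map
of $V$-algebras
\[
\Sigma\colon A\to\bar A,\qquad \Sigma(g_i)=g_{pi}.
\]
The class of $[x^{p(n-1)}]\,h(g(x))$ in $\bar A$ is
$[x^{n-1}]\,h(G(x))=\Sigma(Z_n)$.

Let $k:=\nu_p(n)$. Choose an integral polynomial $\zeta$ in the $q_i$ and $\xi_j$,
homogeneous of degree $k+1$ in the $q_i$, which represents $z_n$. Then
$Z_n\equiv\zeta(v_0,v_1,\dots;g_1,g_p,\dots)$ modulo $I^{k+2}A$. Consequently
$\Sigma(Z_n)$ is represented, modulo $I^{k+2}\bar A$, by
\[
\zeta':=\zeta(v_0,v_1,\dots;g_p,g_{p^2},\dots)\in I^{k+1}A.
\]
Inserting this into \eqref{step1} we find $a\in A$ such that
\begin{equation}\label{step2}
Z_{pn}+v_1g_1^{p-1}\zeta'\equiv pa\pmod{I^{k+3}A}.
\end{equation}
The left-hand side lies in $I^{k+2}A$ by Lemma \ref{image}. Hence
$\rho(a)\in p^{k+1}\cH[t]$, and Proposition \ref{strict} gives $a\in I^{k+1}A$. So
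the class of $pa$ in $\Gamma^{k+2}$ is a multiple of $q_0$. The assertion follows
by reading \eqref{step2} in $\Gamma^{k+2}$.
\end{proof}

\subsubsection{}
\begin{prop}\label{nonzero}
If $p-1$ divides $n$, then $z_n\notin q_0\Gamma$.
\end{prop}
\begin{proof}
By Proposition \ref{recursion} and part 2 of Lemma \ref{regular}, the assertion for
$n$ implies the assertion for $pn$. So we may assume that $p\nmid n$.

We first note that $\beta_n\neq0$ in $\cH/p$. Indeed, the inverse of the additive
series $x+x^p\in\F_p[[x]]$ is additive. So there is a ring homomorphism
$\cH\to\F_p$ which takes $\exp(x)$ to $x+x^p$. It sends $\beta_n$ to
$[x^n](1+x^{p-1})^{-1}=\pm1$.

Now suppose that $z_n=q_0y$ with $y\in\Gamma^0$. Then $y$ is a polynomial in the
$\xi_j$, and Lemma \ref{image} gives $\varphi(y)=n\,t^{n-1}\beta_n$. By \eqref{phi},
a monomial in the $\xi_j$ is mapped to an element $t^w\gamma$, where
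$\gamma\in\cH/p$ is homogeneous of degree at most $w$. Hence the coefficient of
$t^{n-1}$ in $\varphi(y)$ has no component of degree $n$. This contradicts the fact
that $n\beta_n$ is a non-zero element of degree $n$.
\end{proof}

\subsection{The construction of the characteristic class}\label{final}

\subsubsection{}
\begin{theorem}\label{functional}
Assume that $p-1$ divides $n$, and let $k:=\nu_p(n)$. Then there is an additive map
$\chi\colon\cH\to\Z/p^{k+1}$ with $\chi(\Lambda_n)=0$ and $\chi(\beta_n)=1$.
\end{theorem}
\begin{proof}
We claim that $p^k\beta_n\notin\Lambda_n+p^{k+1}\cH$. Otherwise \eqref{lambda}
provides an element $a\in A$ with
\[
\rho(a)\in t^{n-1}\big(p^k\beta_n+p^{k+1}\cH\big).
\]
By Proposition \ref{strict} we have $a\in I^kA$, and its class $y\in\Gamma^k$
satisfies $\varphi(y)=\tau^kt^{n-1}\beta_n$. We compare this with Lemma
\ref{image}. Since $\varphi$ is injective, we get $z_n=n'q_0y$. This contradicts
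Proposition \ref{nonzero}, and the claim follows.

Thus $\beta_n$ generates a copy of $\Z/p^{k+1}$ in the $\Z/p^{k+1}$-module
$\cH/(\Lambda_n+p^{k+1}\cH)$. This copy is an injective module, hence a direct
summand. We let $\chi$ be a projection onto it.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{main}]
For each prime $p$ with $(p-1)\mid n$ choose a map $\chi_p$ as in Theorem
\ref{functional}. By the Chinese remainder theorem there is a homogeneous integral
polynomial $c$ of degree $n$ which, for each of these primes, reduces to
$\chi_p(\Phi_n)$ modulo $p^{1+\nu_p(n)}$.

Since $\chi_p(\beta_n)=1$, the coefficient of $c_1^n$ in $c$ is congruent to $1$
modulo $D_n$. After adding a multiple of $D_nc_1^n$ we can assume that it equals
$1$. This gives part 1.

By Lemma \ref{reduce}, every value of $\theta_c$ is divisible by each of the
pairwise coprime numbers $p^{1+\nu_p(n)}$. It is therefore divisible by their
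product $D_n$. This gives parts 2 and 3.
\end{proof}

\end{document}
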